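\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bk}{\mathbf k}
\newcommand{\bm}{\mathbf m}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bga}{\boldsymbol\gamma}
\newcommand{\CO}{\mathcal O}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CE}{\mathcal E}
\newcommand{\gh}{\mathfrak h}
\newcommand{\gt}{\mathfrak t}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\Gd}{\Gamma^\dagger}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
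\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The critical exponent in the Bethe--Sommerfeld conjecture]
{The critical exponent in the\\ Bethe--Sommerfeld conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge3$ and every lattice we construct a periodic potential $V$ in weak $L^{d/2}$ such that $-\Delta+V$ is bounded below and has Cantor spectrum. If $d\ge5$, this operator is essentially self-adjoint and $V\in H^s$ for all $s<d/2-2$. We also prove that a potential in $L^{d/2}$ produces only finitely many gaps if $d=3,4$, or if $d\ge5$ and the lattice is rational.
\end{abstract}

\maketitle

\section{Introduction}

The Bethe--Sommerfeld conjecture predicts that the operator
\begin{equation}\label{H}
H=-\Delta+V(\bx),\qquad \bx\in\R^d,\quad d\ge2,
\end{equation}
with periodic $V$ has finitely many spectral gaps. It is sometimes posed for every periodic potential for which \eqref{H} is self-adjoint, see \cite[\S5]{DF}. We show that in this form it is false for all $d\ge3$ and all lattices. In our examples $H$ is bounded below, $V$ belongs to weak $L^{d/2}$ on the period cell, and the spectrum contains no interval at all. For $d\ge5$ the potential has $s$ square integrable derivatives for every $s<d/2-2$, so no fixed Sobolev space $H^s$ suffices in all dimensions. We also show that these examples lie exactly on the border. The conjecture holds for every $V\in L^{d/2}$ when $d=3,4$, and in all higher dimensions when the lattice is rational.

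The first positive results are due to V.~Popov and M.~Skriganov \cite{PoS} and B.~Dahlberg and E.~Trubowitz \cite{DT} for $d=2$, to Skriganov \cite{Sk1}, \cite{Sk2} for $d=3$ and for rational lattices, and to B.~Helffer and A.~Mohamed \cite{HM} for $d=4$. L.~Parnovski \cite{Par} settled the case of $C^\infty$ potentials for all dimensions and lattices. See \cite{Vel} for another approach, \cite{PS2} for magnetic operators, and \cite{Kuc} for a survey. Much less is known without smoothness. Bounded potentials are covered when $d=2$ (see \cite{DT}, \cite{PS1}), and Yu.~Karpeshina \cite{Kar} treated a class of singular potentials in dimension three which includes the Coulomb one. Recently H.~Ammari, Y.~Gao and J.~Qiu \cite{AGQ} constructed planar divergence form operators with bounded measurable coefficients and infinitely many gaps; there the perturbation is in the principal part. We know of no earlier counterexample of the form \eqref{H} with a locally integrable potential.

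The exponent $d/2$ is familiar from two neighbouring problems. Z.~Shen \cite{She} proved that the spectrum of \eqref{H} is absolutely continuous for $V\in L^{d/2}$, and H.~Koch and D.~Tataru \cite{KT} showed that unique continuation fails in $L^p$, $p<d/2$. Our construction uses the same scaling as the latter result, but it must also keep the operator bounded below.

Proofs of the conjecture usually come with a lower bound for the overlapping function $\zeta(\la)$, defined in the next section. For $d=2,3,4$ we obtain
\[
\zeta(\la)\gg\la^{\frac{3-d}4},
\]
the bound known for smooth potentials in these dimensions. For rational lattices and $d\ge5$ we obtain $\zeta(\la)\gg1$. We do not prove the positive statement for irrational lattices in dimensions $d\ge5$. For those lattices we show only that the exponent $d/2$ cannot be lowered. Our counterexamples are necessarily unbounded by construction, and they say nothing against the conjecture for bounded potentials.

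Let us describe the proofs informally. Fix an energy $E$ and cut the period cell into equal small cells. If every small cell satisfies
\begin{equation}\label{DN}
\mu_1^{D}<E<\mu_2^{N},
\end{equation}
where $\mu_j^D$ and $\mu_j^N$ are its Dirichlet and Neumann eigenvalues, then bracketing shows that $E$ lies in a gap. On a very small cell a smooth potential gives $\mu_1^D>E$, so \eqref{DN} fails. We repair this by placing at the centre of the cell a \emph{resonator}: a well of tiny radius which holds one state of energy almost exactly $E$. The well is obtained by rounding off the singularity of a Green function. Its norm in $L^p$, $p<d/2$, tends to zero with its radius. If the radii in different cells are of very different sizes, the total weak $L^{d/2}$ norm is bounded independently of the number of cells. The resonators are also almost invisible at energies other than $E$. We can therefore repeat the operation for a dense set of energies without closing the earlier gaps.

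Opening gaps by resonators is an old idea, see \cite{SA} for graphs and \cite{HL}, \cite{Zhi}, \cite{Khr} for media of high contrast, where inequalities like \eqref{DN} also appear. Gaps are added one at a time on finer and finer scales in \cite{AGQ}. The new point here is that this can be done by a potential of critical size, with a uniform lower bound for the operator.

For the positive result we follow the scheme of \cite{DT} and \cite{PS1}: the counting function of the free Floquet operator depends on the quasi-momentum too strongly for the potential to make it constant. For rational lattices this dependence comes from eigenvalues of high multiplicity, as in \cite{Sk1}, \cite{SS}. To admit singular potentials, we estimate the effect of the large values of $V$ by a trace, and that of the remaining part by a Hilbert--Schmidt norm. No smoothness is used.

Section 2 contains the notation and the statements. In section 3 we build one resonator, in section 4 we use it to open one gap, and in section 5 we pass to the limit. Section 6 compares the perturbed and free counting functions, section 7 collects estimates for lattice points, and section 8 proves the positive result.

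\section{Preliminaries}

Let $\Gamma\subset\R^d$ be a lattice and $\CO$ the parallelepiped spanned by a basis of $\Gamma$. The dual lattice and its cell are $\Gd$ and $\CO^\dagger$. We call $\Gamma$ \emph{rational} if, after a dilation, all inner products of vectors of $\Gd$ are integers. Potentials are real, $\Gamma$-periodic and locally integrable. Spaces of potentials always refer to the torus $\R^d/\Gamma$, and $\|V\|_p$ is computed with the normalized measure. The weak space $L^{d/2,\infty}$ consists of those $V$ for which $\vol\{\bx\in\CO:|V(\bx)|>t\}=O(t^{-d/2})$. A pair $(s,p)$ is called \emph{admissible} if
\[
p\ge1,\qquad 0\le s<d/p-2 .
\]

Consider the form
\[
\gh_V[u]=\int\bigl(|\nabla u|^2+V|u|^2\bigr)d\bx,\qquad u\in C_0^\infty(\R^d).
\]
When it is bounded below and closable, $H=H_V$ denotes the self-adjoint operator associated with its closure. This operator is the direct integral over $\bk\in\CO^\dagger$ of operators $H(\bk)$ in $L^2(\CO)$. The form of $H(\bk)$ is the closure of the same integral, taken over $\CO$, on smooth functions with $u(\bx+\bga)=e^{i\bk\cdot\bga}u(\bx)$, $\bga\in\Gamma$. We call such functions $\bk$-periodic. By $N(\la,\bk)$ we denote the number of eigenvalues of $H(\bk)$ below $\la$. For $V=0$ it equals
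\[
N_0(\la,\bk)=\#\{\bxi\in\bk+\Gd:|\bxi|^2<\la\}.
\]

Our first result is the following.

\begin{thm}\label{main1}
Let $d\ge3$, let $\Gamma$ be any lattice, $V_0$ a smooth potential, and $E_1,E_2,\dots$ any real numbers. Then there is a potential $V$ with the following properties.

(i) $V\in L^{d/2,\infty}$, and $V\in W^{s,p}$ for all admissible $(s,p)$. The norm of $V-V_0$ in any one prescribed admissible space can be made arbitrarily small.

(ii) The form $\gh_V$ is bounded below and closable. If $d\ge5$, then $V\in L^2$ and $-\Delta+V$ is essentially self-adjoint on $C_0^\infty(\R^d)$.

(iii) $H_V$ has no eigenvalues, and none of the numbers $E_n$ belongs to its spectrum.

(iv) If $E_n$ increases to $+\infty$, then every $H(\bk)$ has compact resolvent.
\end{thm}

The spectrum of $H_V$ is unbounded above, and an isolated point of it would be an eigenvalue. Taking for $E_n$ all rational numbers, or all natural numbers, we obtain:

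\begin{cor}\label{cantor}
For every $d\ge3$ and every lattice there is a potential satisfying (i) and (ii) for which the spectrum of $H_V$ is a Cantor set, i.e.\ has neither interior nor isolated points. There is another such potential for which all $H(\bk)$ have discrete spectrum and $H_V$ has infinitely many gaps.
\end{cor}

For the second result, write $V=V_+-V_-$ and consider the inequality
\begin{equation}\label{K}
\int V_-|u|^2\le a\int\bigl(|\nabla u|^2+V_+|u|^2\bigr)+a'\int|u|^2,\qquad u\in C_0^\infty(\R^d),
\end{equation}
with constants $a,a'\ge0$. With $a=1$ it just says that $\gh_V$ is bounded below, so it holds for the potentials of theorem \ref{main1}. With $a<1$ it is the hypothesis of the KLMN theorem, and the following facts are standard (see \cite{RS}). The form $\gh_V$ is closable. The form domain of $H(\bk)$ consists of the $\bk$-periodic $H^1$ functions with $V_+|u|^2\in L^1(\CO)$, and \eqref{K} holds for them with integrals over $\CO$. Each $H(\bk)$ has compact resolvent, and its ordered eigenvalues $\la_j(\bk)$ are continuous in $\bk$. The ranges of the functions $\la_j$ are the spectral bands. We let $\zeta(\la)$ be the largest $t$ such that one band contains $[\la-t,\la+t]$.

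\begin{thm}\label{main2}
Let $V$ satisfy \eqref{K} with $a<1$, and assume one of the following:

(a) $d=2$;

(b) $d=3$ and $V\log(2+|V|)\in L^1$;

(c) $d=4$ and $V\in L^p$ for some $p>3/2$;

(d) $d\ge5$, $\Gamma$ is rational, and $V\log(2+|V|)\in L^1$.

\noindent Then the spectrum of $H_V$ contains a half-line. Moreover, for large $\la$ we have $\zeta(\la)\gg\la^{(3-d)/4}$ in cases (a)--(c), and $\zeta(\la)\gg1$ in case (d).
\end{thm}

For $d\ge3$, a potential in $L^{d/2}$ satisfies \eqref{K} with any $a>0$ by the Sobolev inequality. Also $H^{d/2-2}\subset L^{d/2}$ for $d\ge5$. Thus the two theorems give:

\begin{cor}\label{sharp}
Let $d=3,4$, or let $d\ge5$ and $\Gamma$ be rational. The conjecture is true for all $V\in L^{d/2}$ and false for some $V\in L^{d/2,\infty}$. Within $L^{d/2,\infty}$ it is true under \eqref{K} with $a<1$, and false in general for $a=1$. If $d\ge5$ and $s\ge0$, it is true for all $V\in H^s$ if and only if $s\ge d/2-2$.
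\end{cor}

We write $f\ll g$ if $f\le Cg$, and $f\asymp g$ if $f\ll g\ll f$. The ball of radius $r$ about the origin is $B(r)$. The norm $\|\cdot\|$ without a subscript is the $L^2$ norm of a function. In sections 3--5 we assume $d\ge3$. In sections 6--8 the number $\la=\rho^2$ is large.

\section{A single resonator}

Fix an open parallelepiped $\CQ$ which is centred at the origin, is homothetic to $\CO$, and contains the closure of $B(1)$. Let $W$ be a real smooth function on $\overline\CQ$ with $|W|\le\ep_0$. The number $\ep_0\le1/2$ depends only on $\CQ$ and will be fixed in lemma \ref{reverse}. The parameter $b>0$ is small, and how small it must be may depend on $W$ and $\ep_0$. The implied constants in this section do not depend on $W$, $\ep_0$ or $b$.

\begin{lem}\label{green}
Put $\Psi_0=|\bx|^{2-d}-1$. There is a function $\Psi$, smooth on $\overline{B(1)}\setminus\{0\}$, which satisfies there $\Delta\Psi=W\Psi$ and $|\Psi-\Psi_0|\le\Psi_0/2$. Moreover, $b^{d-2}\Psi(b\bx)\to|\bx|^{2-d}$ in $C^\infty_{\rm loc}(\R^d\setminus\{0\})$ as $b\to0$.
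\end{lem}

\begin{proof}
Let $G$ be the Green operator of the Dirichlet Laplacian in $B(1)$. Then
\[
F(\bx):=(G\Psi_0)(\bx)=\int_{|\bx|}^1\Bigl(\frac{r^{3-d}}2-\frac rd\Bigr)dr .
\]
Hence $0\le F\le\Psi_0/2$, and $F=o(\Psi_0)$ at the origin. Since $G$ preserves positivity, the series $\Psi=\sum_{j\ge0}(-GW)^j\Psi_0$ converges and $|\Psi-\Psi_0|\le F$. Its sum solves the equation away from the origin, and it is smooth there by elliptic regularity. The functions $b^{d-2}\Psi(b\bx)$ converge locally uniformly and solve the equation with potential $b^2W(b\bx)$. Interior estimates give the convergence of derivatives.
\end{proof}

For $u\in H^1(\CQ)$ put
\[
\omega(u)=-\int_{|\bx|=1}u\,\partial_r\Psi\,dS .
\]
By lemma \ref{green}, $-\partial_r\Psi\asymp1$ on the unit sphere. Therefore $|\omega(u)|\ll\|u\|_{H^1}$ and $\omega(1)\gg1$. Applying the Poincar\'e inequality to $u$ minus its mean, we get
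\begin{equation}\label{poinc}
\|u\|_{H^1}^2\le C_1\bigl(\|\nabla u\|^2+|\omega(u)|^2\bigr),
\end{equation}
where $C_1$ depends only on $\CQ$.

Now we round off the singularity of $\Psi$. Fix a smooth $\vartheta$ with $0\le\vartheta\le1$, equal to $1$ on $B(1)$ and to $0$ outside $B(2)$. Put $\varrho=(|\bx|^2+b^4)^{1/2}$, and define in $B(1)$
\begin{equation}\label{phiU}
\phi=\vartheta(\bx/b)\,b^2\varrho^{-d}+\bigl(1-\vartheta(\bx/b)\bigr)\Psi,\qquad
U=\frac{\Delta\phi}{\phi}-W .
\end{equation}
Extend both functions by zero to $\CQ$. Then $\phi$ is smooth and positive in $B(1)$ and belongs to $H^1_0(\CQ)$. The potential $U$ is smooth and vanishes outside $B(2b)$.

\begin{lem}\label{size}
For small $b$ we have
\begin{gather}
\phi\asymp b^2\varrho^{-d}+\varrho^{2-d}\quad\text{in }B(1/2),\label{phisize}\\
|\partial^\alpha U|\ll\varrho^{-2-|\alpha|},\qquad|\alpha|\le d.\label{Usize}
\end{gather}
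As $b\to0$, we have $U\to0$ in every admissible $W^{s,p}$, $\|\phi\|\to\infty$, and $\phi/\|\phi\|\to0$ weakly in $L^2$.
\end{lem}

\begin{proof}
The estimate \eqref{phisize} follows from \eqref{phiU} and lemma \ref{green}. In $B(2b)$ we have $|\partial^\alpha\phi|\ll\phi\varrho^{-|\alpha|}$ for $|\alpha|\le d+2$. This is explicit in $B(b)$, and for $b\le|\bx|\le2b$ it follows from the last statement of lemma \ref{green}. Since $\varrho\le3b$ in $B(2b)$, the derivatives of $W$ are absorbed for small $b$, and \eqref{Usize} follows.

Split $U$ by a smooth dyadic partition of unity in $\varrho$. The piece on which $\varrho\asymp r$ has $W^{m,p}$ norm $O(r^{d/p-2-m})$ for integers $0\le m\le d$. By interpolation the same holds with $s$ in place of $m$. Summing over dyadic $r\ll b$ gives $\|U\|_{W^{s,p}}=O(b^{d/p-2-s})$.

Finally, integration over $B(b^2)$ gives $\|\phi\|^2\gg b^{4-2d}$, while $\phi$ stays bounded outside any fixed neighbourhood of the origin.
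\end{proof}

Let
\[
\gt[u,v]=\int_\CQ\bigl(\nabla u\cdot\nabla\bar v+(W+U)u\bar v\bigr),\qquad \gt[u]=\gt[u,u],
\]
for $u,v\in H^1(\CQ)$. Since $(-\Delta+W+U)\phi=0$ in $B(1)$, Green's formula gives
\begin{equation}\label{greenf}
\gt[u,\phi]=-\omega(u),\qquad \gt[\phi]=\omega(\phi)=0 .
\end{equation}
Denote by $\ell(u)$ the mean of $u/\phi$ over $B(b^2)$, so that $\ell(\phi)=1$. The next lemma says that the resonator holds only one state.

\begin{lem}\label{coercive}
There is $c_1>0$, depending only on $\CQ$, such that for small $b$ and all $u\in H^1(\CQ)$ with $\ell(u)=0$,
\[
\gt[u]\ge c_1\|\nabla u\|^2-2\ep_0\|u\|^2 .
\]
\end{lem}

\begin{proof}
Suppose first that $u$ vanishes outside $B(1/2)$, and write $u=\phi v$. Integration by parts gives $\gt[u]=\int\phi^2|\nabla v|^2$. We claim that
\begin{equation}\label{hardy}
\int\phi^2\varrho^{-2}|v|^2\ll\int\phi^2|\nabla v|^2 .
\end{equation}
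Put $r_0=b^2$. On $B(r_0)$ the function $v$ has mean zero, $\varrho\asymp r_0$, and $\phi$ is constant up to bounded factors. The Poincar\'e and trace inequalities therefore give
\begin{equation}\label{core}
\int_{B(r_0)}\phi^2\varrho^{-2}|v|^2+r_0^{-1}\int_{|\bx|=r_0}\phi^2|v|^2\,dS\ll\int_{B(r_0)}\phi^2|\nabla v|^2 .
\end{equation}
For $r_0\le r=|\bx|\le1/2$ we have $r^{d-2}\phi^2\asymp b^4r^{-d-2}+r^{2-d}$ by \eqref{phisize}. For $\sigma>0$, integration by parts and the Cauchy--Schwarz inequality give, on each ray,
\[
\int_{r_0}^\infty r^{-\sigma-1}|v|^2dr\le\frac2\sigma r_0^{-\sigma}|v(r_0)|^2+\frac4{\sigma^2}\int_{r_0}^\infty r^{1-\sigma}|\partial_rv|^2dr .
\]
Take this with $\sigma=d+2$, multiply by $b^4$, add the same inequality with $\sigma=d-2$, and integrate over the rays. The boundary term is controlled by \eqref{core}, and \eqref{hardy} follows. Since $|W+U|\ll\varrho^{-2}$ in $B(1/2)$, we conclude that
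\begin{equation}\label{inner}
\|\nabla u\|^2\le\gt[u]+C\int\varrho^{-2}|u|^2\ll\gt[u].
\end{equation}

For general $u$, let $\theta$ equal $0$ in $B(2b)$, equal $\pi/2$ outside $B(1/2)$, and be linear in $\log|\bx|$ in between. Put $u_1=u\cos\theta$ and $u_2=u\sin\theta$. Then
\[
\|\nabla u_1\|^2+\|\nabla u_2\|^2=\|\nabla u\|^2+X,\qquad \gt[u]=\gt[u_1]+\gt[u_2]-X,
\]
where $X=\int|\nabla\theta|^2|u|^2$. By Hardy's inequality, $X\ll(\log b)^{-2}\|u\|^2_{H^1}$. We have $\ell(u_1)=0$, so \eqref{inner} applies to $u_1$. Also $Uu_2=0$, so $\gt[u_2]\ge\|\nabla u_2\|^2-\ep_0\|u\|^2$. Hence
\[
\gt[u]\ge c\|\nabla u\|^2-\ep_0\|u\|^2-C(\log b)^{-2}\|u\|_{H^1}^2,
\]
which proves the lemma.
\end{proof}

\begin{lem}\label{reverse}
If $\ep_0$ is small enough, then for small $b$ the Dirichlet and Neumann eigenvalues of $-\Delta+W+U$ in $\CQ$ satisfy $\mu_1^D<0<\mu_2^N$.
\end{lem}

\begin{proof}
Take a real $g\in C_0^\infty(\CQ)$ with $\omega(g)=1$. By \eqref{greenf}, $\gt[t\phi+g]=\gt[g]-2t$, which is negative for large $t$. Thus $\mu_1^D<0$.

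Now fix $\ep_0$ so that $2\ep_0C_1<\min(c_1,2)$. Write $u\in H^1(\CQ)$ as $u=t\phi+u'$ with $t=\ell(u)$. Then $\ell(u')=0$, $\omega(u')=\omega(u)$, and
\[
\gt[u]=\gt[u']-2\re\bigl(\bar t\,\omega(u')\bigr).
\]
On the hyperplane $\ell(u)+\omega(u)=0$ we have $t=-\omega(u')$. There lemma \ref{coercive} and \eqref{poinc} give
\[
\gt[u]=\gt[u']+2|\omega(u')|^2\ge\bigl(C_1^{-1}\min(c_1,2)-2\ep_0\bigr)\|u'\|_{H^1}^2 .
\]
This is positive unless $u'=0$, in which case also $t=0$. So $\gt$ is positive on a subspace of codimension one, and $\mu_2^N>0$.
\end{proof}

\section{Opening a gap at a given energy}

\begin{lem}\label{onegap}
Let $W$ be a smooth periodic potential and $E\in\R$. There are smooth periodic potentials $U_b$, defined for small $b>0$, such that $H_b:=H_{W+U_b}$ has the following properties.

(i) $E\notin\sigma(H_b)$.

(ii) As $b\to0$, we have $U_b\to0$ in every admissible $W^{s,p}$ and $\vol(\CO\cap\supp U_b)\to0$. Also, for all $t>0$,
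\begin{equation}\label{weak}
\vol\{\bx\in\CO:|U_b(\bx)|>t\}\le C_2t^{-d/2},
\end{equation}
where $C_2$ does not depend on $W$, $E$ or $b$.

(iii) A compact set disjoint from $\sigma(H_W)\cup\{E\}$ is disjoint from $\sigma(H_b)$ for small $b$.

(iv) Let $E'<E$ and $E'\notin\sigma(H_W)$. Then for small $b$ the quantity $\max_\bk N(E',\bk)$ is not larger for $H_b$ than for $H_W$.

(v) $H_b\to H_W$ in the strong resolvent sense as $b\to0$.
\end{lem}

\begin{proof}
Cut $\CO$ into equal parallelepipeds $\CQ_j=\bx_j+h\CQ$, $j=1,\dots,J$. We fix $h$ so small that the functions
\[
W_j(\by)=h^2\bigl(W(\bx_j+h\by)-E\bigr)
\]
satisfy $|W_j|\le\ep_0$. Apply section 3 to $W_j$ with the parameter $b_j=b^{2^j}$, and call the resulting potential $U^{(j)}$. Put $U_b(\bx_j+h\by)=h^{-2}U^{(j)}(\by)$ and extend $U_b$ periodically.

By lemma \ref{reverse} and scaling, every $\CQ_j$ satisfies \eqref{DN}. Dirichlet--Neumann bracketing gives, for the eigenvalues of $H_b(\bk)$,
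\[
\la_J(\bk)\le\max_j\mu_1^D(\CQ_j)<E<\min_j\mu_2^N(\CQ_j)\le\la_{J+1}(\bk).
\]
This proves (i).

In (ii) only \eqref{weak} needs a proof. By \eqref{Usize}, the set where $|U^{(j)}|>th^2$ lies in
\[
B(2b_j)\cap\{|\by|^2+b_j^4<r^2\},\qquad r=Ch^{-1}t^{-1/2}.
\]
This set is empty unless $b_j^2<r$. For the first $j$ with $b_j^2<r$ its volume is $O(r^d)$. For all larger indices together the volume is $O(b_{j+1}^d)=O(r^d)$, since $b_{j+1}=b_j^2$. Multiplying by $h^d$, we get \eqref{weak}.

For the remaining statements we need two facts about the limit $b\to0$. From now on constants may depend on $W$ and $E$, but not on $b$ or $\bk$. Transfer the functions $\phi$ to the cells $\CQ_j$ and normalize them in $L^2$; call the results $\phi_j$. They belong to the form domain of every $H_b(\bk)$. Each $u$ in that domain can be written as
\[
u=\sum_j\tau_j\phi_j+u',
\]
where $u'$ is annihilated by the functional $\ell$ of each cell. Let $\gh_b$ be the form of $H_b(\bk)-E$. By \eqref{greenf} and lemma \ref{size},
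\begin{equation}\label{decouple}
\gh_b[\phi_j]=0,\qquad |\gh_b[u,\phi_j]|+|(u',\phi_j)|\le o(1)\|u'\|_{H^1}.
\end{equation}
For the last term we used that $\phi_j\to0$ weakly and that $H^1(\CO)$ is compactly embedded in $L^2(\CO)$. Put $Y^2=\sum|\tau_j|^2+\|u'\|_{H^1}^2$. Lemma \ref{coercive} and \eqref{decouple} give
\begin{align*}
\gh_b[u]&\ge c_1\|\nabla u'\|^2-C\|u'\|^2-o(1)Y^2,\\
\|u\|^2&\ge\sum|\tau_j|^2+\|u'\|^2-o(1)Y^2 .
\end{align*}
This yields the first fact: for small $b$,
\begin{equation}\label{apriori}
Y^2\ll\gh_b[u]+C'\|u\|^2 .
\end{equation}
In particular, the operators $H_b$ are uniformly bounded below.

The second fact is a compactness property. Let $b\to0$ along a sequence, and suppose that
\begin{equation}\label{seq}
(H_b(\bk_b)-z_b)u_b=g,\qquad\|u_b\|\ll1,\qquad\bk_b\to\bk,\qquad z_b\to z\ne E,
\end{equation}
with $g\in L^2(\CO)$ fixed. We claim that a subsequence of $u_b$ converges in $L^2(\CO)$ to a solution of $(H_W(\bk)-z)u=g$.

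Indeed, $\gh_b[u_b]$ is bounded, so $Y$ is bounded by \eqref{apriori}. Testing \eqref{seq} against $\phi_j$, we get
\[
(z_b-E)(u_b,\phi_j)=\gh_b[u_b,\phi_j]-(g,\phi_j)\to0 .
\]
By \eqref{decouple} this implies $\tau_j\to0$. Along a subsequence, $u_b'$ converges weakly in $H^1$ and strongly in $L^2$ to a $\bk$-periodic function $u$. Thus $u_b\to u$ in $L^2$. Let $v$ be smooth, $\bk$-periodic, and zero near all the points $\bx_j$. Then $U_bv=0$ for small $b$. Testing \eqref{seq} against $e^{i(\bk_b-\bk)\cdot\bx}v$ and passing to the limit, we obtain
\[
\int_\CO\bigl(\nabla u\cdot\nabla\bar v+(W-z)u\bar v\bigr)=(g,v).
\]
Such $v$ are dense among $\bk$-periodic $H^1$ functions, because points have zero capacity. The claim follows.

Applied to normalized eigenfunctions, with $g=0$, the claim gives (iii). It also shows that an orthonormal family of eigenfunctions of $H_b(\bk_b)$ with eigenvalues below $E'$ subconverges to an orthonormal family of eigenfunctions of $H_W(\bk)$ with eigenvalues at most $E'$. This gives (iv). Finally, for fixed $\bk$ and non-real $z$ the claim gives strong convergence of $(H_b(\bk)-z)^{-1}$. Dominated convergence in the direct integral then gives (v).
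\end{proof}

\section{Construction of the counterexample}

In this section we prove theorem \ref{main1}. We construct smooth potentials $V_n=V_{n-1}+U_n$, and $V$ will be their limit. Put $H_n=H_{V_n}$ and $\nu_n=\inf\sigma(H_n)$. Adding a constant to $V_0$ and to all $E_n$, we may assume $\nu_0=2$. We will keep $\nu_n\ge1$, so that $R_n:=H_n^{-1}$ satisfies $0\le R_n\le1$.

Let $\psi_n$ be the positive periodic ground state of $H_n$, and put $\ba_n=\nabla\log\psi_n$. Then $V_n=\dive\ba_n+|\ba_n|^2+\nu_n$, so that
\begin{equation}\label{ground}
\gh_{V_n}[u]=\|\nabla u-\ba_nu\|^2+\nu_n\|u\|^2 .
\end{equation}

\begin{lem}\label{riccati}
Let $E\in\sigma(H_{n-1})$, and let $U_n=U_b$ be given by lemma \ref{onegap} with $W=V_{n-1}$. Then $\nu_n\to\nu_{n-1}$ and $\ba_n\to\ba_{n-1}$ in $L^2(\CO)$ as $b\to0$.
\end{lem}

\begin{proof}
Put $\psi=\psi_{n-1}$ and $\bc=\ba_n-\ba_{n-1}$. Subtracting the formulas for $V_n$ and $V_{n-1}$ and multiplying by $\psi^2$, we get
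\[
\dive(\psi^2\bc)+\psi^2|\bc|^2+(\nu_n-\nu_{n-1})\psi^2=\psi^2U_b .
\]
The first term has zero integral over $\CO$, and the integral of the right side tends to zero. Since $E\ge\nu_{n-1}$, lemma \ref{onegap}(iv) gives $\liminf(\nu_n-\nu_{n-1})\ge0$. Hence the integrals of both remaining terms tend to zero.
\end{proof}

Fix a sequence $f_i$ which is dense in the unit ball of $L^2(\R^d)$. On the set of operators $0\le R\le1$, the metric
\[
\dist(R,R')=\sum_i2^{-i}\|(R-R')f_i\|
\]
is complete and induces strong convergence. Enumerate the admissible pairs with rational $s$ and $p$, and put the prescribed pair from part (i) of the theorem in front of them. Let $\|\cdot\|_{(n)}$ be the sum of the first $n$ corresponding norms, of $\|\cdot\|_1$, and, if $d\ge5$, of $\|\cdot\|_2$. Let $\kappa_0\in(0,1)$ be arbitrarily small.

Suppose that $V_{n-1}$, a number $\kappa_{n-1}>0$, and compact intervals $I_1,\dots,I_{n-1}$ disjoint from $\sigma(H_{n-1})$ have been chosen. If $E_n\notin\sigma(H_{n-1})$, put $U_n=0$. Otherwise take $U_n=U_b$ from lemma \ref{onegap} with $W=V_{n-1}$ and $E=E_n$. By lemmas \ref{onegap} and \ref{riccati} we can choose $b$ so small that:

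(I) $\sigma(H_n)$ does not meet $I_1,\dots,I_{n-1}$ and does not contain $E_n$;

(II) $|\nu_n-\nu_{n-1}|+\|\ba_n-\ba_{n-1}\|_{L^2(\CO)}\le2^{-n}$;

(III) $\|U_n\|_{(n)}+\dist(R_n,R_{n-1})\le2^{-n}\kappa_{n-1}$;

(IV) if $n\ge2$, then $\vol(\CO\cap\supp U_n)\le2^{-n}(2M_{n-1})^{-d/2}$, where $M_n=\sum_{j\le n}(1+\|U_j\|_\infty)$;

(V) for each $i<n$ with $E_i<E_n$, the number $\max_\bk N(E_i,\bk)$ does not increase when we pass from $H_{n-1}$ to $H_n$.

Choose a compact interval $I_n$ which is disjoint from $\sigma(H_n)$ and has $E_n$ in its interior. It remains to choose $\kappa_n$. Since $H_n\ge1$ is essentially self-adjoint on $C_0^\infty$, there are $u_{n,i}\in C_0^\infty(\R^d)$ with
\begin{equation}\label{uni}
\|H_nu_{n,i}-f_i\|\le1/n,\qquad i\le n .
\end{equation}
By Thomas' theorem \cite{Tho}, the spectrum of a Schr\"odinger operator with smooth periodic potential is absolutely continuous. So the spectral measures of $R_n$ have no atoms, and for some $\eta_n>0$ the operator $R=R_n$ satisfies
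\begin{equation}\label{noatoms}
\max_{0\le t\le1}\eta_n\|(R-t-\sqrt{-1}\,\eta_n)^{-1}f_i\|<1/n,\qquad i\le n .
\end{equation}
This is an open condition on $R$; the device is taken from \cite{Sim}. Choose $0<\kappa_n\le\kappa_{n-1}$ so small that \eqref{noatoms} holds whenever $\dist(R,R_n)\le\kappa_n$, and that every periodic $Y$ with $\|Y\|_{(n)}\le\kappa_n$ satisfies, for $i\le n$,
\begin{equation}\label{tail}
\int|Y||u_{n,i}|^2\le1/n\qquad\text{and, if $d\ge5$,}\qquad\|Yu_{n,i}\|\le1/n .
\end{equation}
This completes the inductive step.

\begin{proof}[Proof of theorem \ref{main1}]
By (III), $V_n$ converges to some $V$ in all the enumerated spaces, and hence in every admissible space. Also $R_n$ converges strongly to some $R_\infty$, and
\[
\|V-V_n\|_{(n)}\le\kappa_n,\qquad\dist(R_\infty,R_n)\le\kappa_n .
\]
The prescribed norm of $V-V_0$ is at most $\kappa_0$. Given $t>0$, choose $n\ge1$ with $M_{n-1}\le t/2<M_n$, where $M_0=0$. Up to a null set, $|V-V_0|>t$ is possible only where $|U_n|>t/2$, or on the supports of $U_m$, $m>n$. By \eqref{weak} and (IV), these sets meet $\CO$ in volume $O(t^{-d/2})$. This proves (i).

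By (II), $\nu_n\to\nu\ge1$ and $\ba_n\to\ba$ in $L^2_{\rm loc}$. Passing to the limit in \eqref{ground}, we get
\[
\gh_V[u]=\|\nabla u-\ba u\|^2+\nu\|u\|^2,\qquad u\in C_0^\infty(\R^d).
\]
The adjoint of $\nabla-\ba$ is defined on all smooth compactly supported vector fields. Hence $\nabla-\ba$ is closable, and so is $\gh_V$. Thus $H=H_V\ge1$ is defined. If $d\ge5$, then \eqref{uni} and \eqref{tail} give $\|(-\Delta+V)u_{n,i}-f_i\|\le2/n$. So the strictly positive symmetric operator $-\Delta+V$ on $C_0^\infty$ has dense range, and it is essentially self-adjoint. This proves (ii).

Next we show that $H^{-1}=R_\infty$. We have
\[
(H^{-1}f,f)=\sup_{u\in C_0^\infty}\bigl(2\re(f,u)-\gh_V[u]\bigr),
\]
and the same formula holds for $H_n$. Since $\gh_{V_n}[u]\to\gh_V[u]$ for each $u$, it follows that $H^{-1}\le R_\infty$. On the other hand, by \eqref{uni},
\begin{align*}
2\re(f_i,u_{n,i})-\gh_{V_n}[u_{n,i}]&=(R_nf_i,f_i)-\|R_n^{1/2}(H_nu_{n,i}-f_i)\|^2\\
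&\ge(R_nf_i,f_i)-1/n .
\end{align*}
Together with \eqref{tail}, this gives $(H^{-1}f_i,f_i)\ge(R_nf_i,f_i)-2/n$ for $n\ge i$. Hence $H^{-1}\ge R_\infty$.

Thus $H_n\to H$ in the strong resolvent sense. By (I), the interval $I_j$ is disjoint from $\sigma(H_n)$ for all $n\ge j$. Therefore its interior, and in particular $E_j$, is outside $\sigma(H)$ (see \cite[Theorem VIII.24]{RS}). Further, $R_\infty$ satisfies \eqref{noatoms} for all $n$. If $\psi$ were a normalized eigenfunction of $R_\infty$, this would give $|(f_i,\psi)|<1/n$ for all $i\le n$, which is impossible. This proves (iii).

Finally, let $E_n$ increase to $+\infty$. By (V), for each $i$ there is $n_i$ such that $H_n(\bk)$ has at most $n_i$ eigenvalues below $E_i$, for all $n\ge i$ and all $\bk$. So on any $(n_i+1)$-dimensional space of smooth $\bk$-periodic functions, the maximal Rayleigh quotient of $H_n(\bk)$ is at least $E_i$. Letting $n\to\infty$, we get the same for $H(\bk)$. The min-max principle now gives (iv).
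\end{proof}

\section{Comparison of counting functions: general result}

We turn to theorem \ref{main2}. Assume \eqref{K} with $a<1$, and put
\[
\ep=\frac{1-a}{1+a},\qquad K=2\ep^{-1/2}.
\]
For $0<\de\le\rho$ define $A(\bxi)=|\bxi|^2-\la$, $D(\bxi)=|A(\bxi)|+\de$, and
\begin{equation}\label{S}
S_1(\bk)=\sum_{\bxi}\frac1{D(\bxi)},\qquad S_2(\bk,\bm)=\sum_{\bxi}\frac1{D(\bxi)D(\bxi+\bm)} .
\end{equation}
Both sums run over $\bxi\in\bk+\Gd$ with $|\bxi|\le K\rho$. The Fourier coefficients $\hat V(\bm)$, $\bm\in\Gd$, are normalized so that $\hat V(0)$ is the mean of $V$.

\begin{lem}\label{compare}
Let $V=V'+V''$, where $V'$ is bounded with mean zero and $|V''|\le|V|+1$. Put
\[
\CE(\bk)=\|V''\|_1S_1(\bk)+\sum_{\bm\ne0}|\hat V'(\bm)|^2S_2(\bk,\bm).
\]
Then for large $\la$ and all $\bk$,
\begin{align*}
N(\la+\de,\bk)&\le N_0(\la+3\de,\bk)+C\CE(\bk),\\
N(\la-\de,\bk)&\ge N_0(\la-3\de,\bk)-C\CE(\bk).
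\end{align*}
The constant $C$ and the lower bound for $\la$ depend only on $a$ and $a'$.
\end{lem}

\begin{proof}
Expand $\bk$-periodic functions in the normalized exponentials $e^{i\bxi\cdot\bx}$, $\bxi\in\bk+\Gd$, with coefficients $\hat u(\bxi)$. Let $P$ be the projection onto those with $|\bxi|\le K\rho$, and let $D$ also denote multiplication of $\hat u$ by $D(\bxi)$. For $u$ in the form domain put $u_1=Pu$ and $u_2=u-u_1$. Let $T=V'-(I-P)V'(I-P)$. Then
\[
\int V|u|^2=\int V|u_2|^2+(Tu,u)+\int V''|u_1|^2+2\re\int V''u_1\bar u_2 .
\]
The last two terms together are bounded in modulus by
\[
\frac2\ep\int|V''||u_1|^2+\ep\int|V||u_2|^2+\|u_2\|^2 .
\]
Since $a(1+\ep)=1-\ep$, the inequality \eqref{K} gives
\[
\|\nabla u_2\|^2+\int(V-\ep|V|)|u_2|^2\ge\ep\|\nabla u_2\|^2-2a'\|u_2\|^2 .
\]
Consequently,
\begin{equation}\label{lower}
\gh_V[u]\ge\|\nabla u_1\|^2+\ep\|\nabla u_2\|^2-(2a'+1)\|u_2\|^2-X[u],
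\end{equation}
where $X[u]=|(Tu,u)|+2\ep^{-1}\int|V''||u_1|^2$.

The squared Hilbert--Schmidt norm of $D^{-1/2}TD^{-1/2}$ is at most $2\sum|\hat V'(\bm)|^2S_2(\bk,\bm)$. The trace of the non-negative operator $D^{-1/2}P|V''|PD^{-1/2}$ equals $\|V''\|_1S_1(\bk)$. So these two operators have at most $C\CE(\bk)$ eigenvalues of modulus greater than $\ep^2/8$. Require $D^{1/2}u$ to be orthogonal to the corresponding eigenvectors. This defines a subspace $\mathfrak L$ of codimension at most $C\CE(\bk)$, on which
\[
X[u]\le\frac\ep2\sum D(\bxi)|\hat u(\bxi)|^2 .
\]

For $u\in\mathfrak L$, \eqref{lower} gives $\gh_V[u]-(\la+\de)\|u\|^2\ge\sum w(\bxi)|\hat u(\bxi)|^2$, where
\[
w=\begin{cases}A-\de-D/2,&|\bxi|\le K\rho,\\ \ep|\bxi|^2/2-\la-\de-2a'-1,&|\bxi|>K\rho.\end{cases}
\]
In the second line we used $D\le|\bxi|^2$. For large $\la$ we have $w\ge0$ whenever $A\ge3\de$. This proves the first inequality.

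For the second, let $u\in\mathfrak L$ be a non-zero combination of exponentials with $A<-3\de$. Then $u_2=0$, and
\[
\gh_V[u]-(\la-\de)\|u\|^2\le\sum(A+\de+D/2)|\hat u|^2<0 .
\]
These functions, with zero, form a space of dimension at least $N_0(\la-3\de,\bk)-C\CE(\bk)$.
\end{proof}

\section{Lattice points}

We now average over the quasi-momentum. The average $\langle\,\cdot\,\rangle$ is defined differently in the two lemmas below. Put
\[
\Delta_\de(\bk)=N_0(\la+3\de,\bk)-N_0(\la-3\de,\bk).
\]

\begin{lem}\label{lowdim}
Let $2\le d\le4$ and $\rho^{-1}\le\de\le\rho$. Put $\langle F\rangle=\int_{\CO^\dagger}F(\bk)d\bk$. Then, uniformly in $n\in\R$,
\[
\langle|N_0(\la,\cdot)-n|\rangle\gg\rho^{\frac{d-1}2},\qquad\langle\Delta_\de\rangle\ll\de\rho^{d-2},\qquad\langle S_1\rangle\ll\rho^{d-2}\log\rho .
\]
If $d\ge3$, then also $\langle S_2(\cdot,\bm)\rangle\ll\rho^{d-3}\log^2\rho$, uniformly in $\bm\in\Gd\setminus\{0\}$.
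\end{lem}

\begin{proof}
Averaging turns sums over $\bk+\Gd$ into integrals over $\R^d$. This gives the second and third estimates at once. For the first we argue as in \cite{DT}. If $0\ne\bga\in\Gamma$, then
\begin{align*}
\int_{\CO^\dagger}(N_0(\la,\bk)-n)e^{i\bk\cdot\bga}d\bk&=\int_{B(\rho)}e^{i\bxi\cdot\bga}d\bxi\\
&=c_{\bga}\rho^{\frac{d-1}2}\Bigl(\cos\bigl(\rho|\bga|-\tfrac{(d+1)\pi}4\bigr)+O(\rho^{-1})\Bigr),
\end{align*}
with $c_{\bga}>0$, by the asymptotics of the Bessel function $J_{d/2}$. Since $d\not\equiv1\pmod4$, the periodic functions $\cos(t-(d+1)\pi/4)$ and $\cos(2t-(d+1)\pi/4)$ have no common zero. So for each $\rho$ one of the two vectors $\bga$, $2\bga$ gives the required bound.

For $S_2$, write $\bxi=t\bm/|\bm|+\bxi'$ with $\bxi'\perp\bm$. Use $t$, $A=A(\bxi)$ and the direction of $\bxi'$ as coordinates. The Jacobian is $|\bxi'|^{d-3}/2\ll\rho^{d-3}$. Hence
\[
\langle S_2\rangle\ll\rho^{d-3}\int_{|A|\le K^2\la}\frac{dA}{|A|+\de}\int_{|t|\le K\rho}\frac{dt}{\bigl|A+2t|\bm|+|\bm|^2\bigr|+\de}.
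\]
Since $|\bm|\gg1$, each of the two integrals is $O(\log\rho)$.
\end{proof}

For rational lattices we use a classical theorem of Walfisz and Landau \cite{Wal}, \cite{Lan}. If $\Lambda$ is a rational lattice in dimension $d\ge5$, then
\begin{equation}\label{landau}
\#\{\bxi\in\Lambda:|\bxi|^2<\mu\}=\frac{\vol B(1)}{\det\Lambda}\,\mu^{d/2}+O(\mu^{d/2-1}),\qquad\mu\ge1 .
\end{equation}

\begin{lem}\label{rational}
Let $d\ge5$, and let all inner products in $\Gd$ be integers. There is $f\in C_0^\infty(\R^d)$ with the following property. For every large $\la$ one can choose $\bk_0$ such that the average
\[
\langle F\rangle=\int F(\bk_0+\by/\rho)|f(\by)|d\by
\]
satisfies, uniformly in $n\in\R$ and $\rho^{-2}\le\de\le1$,
\[
\langle|N_0(\la,\cdot)-n|\rangle\gg\rho^{d-2},\qquad\langle\Delta_\de\rangle\ll\de\rho^{d-2}.
\]
Moreover, for each fixed $\de$ and uniformly in $\bm\in\Gd\setminus\{0\}$,
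\[
\langle S_1\rangle\ll\rho^{d-2}\log\rho,\qquad\langle S_2(\cdot,\bm)\rangle\ll\rho^{d-7/3}\log^2\rho .
\]
\end{lem}

\begin{proof}
Fix $0\ne\bm_0\in\Gd$ and an odd prime $q$ not dividing $|\bm_0|^2$. The rational lattice $\Lambda=\Gd+\Z\bm_0/q$ is the disjoint union of the cosets $\Lambda_j=j\bm_0/q+\Gd$, $0\le j<q$. On $\Lambda_j$ we have
\[
q|\bxi|^2\in\alpha_j+\Z,\qquad\alpha_j=j^2|\bm_0|^2/q .
\]
Apply \eqref{landau} to $\Lambda$ and to $\Gd$. We see that each value of $|\bxi|^2$ of size $O(\la)$ is taken $O(\rho^{d-2})$ times on $\Lambda$. We also see that, for a large fixed $L$, the shell $|A|\le L$ contains $\gg\rho^{d-2}$ points of $\Lambda_0$, and $\gg\rho^{d-2}$ points of some $\Lambda_j$ with $j\ne0$. For $j\ne0$ we have $2\alpha_j\notin\Z$. So one of these two cosets satisfies
\begin{equation}\label{sine}
|\sin2\pi(\alpha-q\la)|\gg1,
\end{equation}
where $\alpha$ is the corresponding number $\alpha_0$ or $\alpha_j$. Denote this coset by $\bk_0+\Gd$.

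Let $\chi\in C_0^\infty(\R)$ be even, non-negative, and equal to $1$ on $[-L,L]$. Put $\Phi(t)=\chi(t)\sin2\pi qt$. There is a radial $f\in C_0^\infty(\R^d)$ such that, for all unit vectors $\be$ and all $t$,
\begin{equation}\label{radon}
\int_{t+2\by\cdot\be<0}f(\by)d\by=\Phi(t);\qquad\text{in particular, }\int f=0 .
\end{equation}
Indeed, let $F$ be the Fourier transform of the even function $-2\Phi'(2t)$, and let $f$ have Fourier transform $F(|\mathbf z|)$. This function decays rapidly on $\R^d$. It extends to $\mathbb C^d$ as the entire function $F(\sqrt{\mathbf z\cdot\mathbf z})$, and $|\im\sqrt{\mathbf z\cdot\mathbf z}|\le|\im\mathbf z|$. So $f\in C_0^\infty$ by the Paley--Wiener--Schwartz theorem. The integral of $f$ over the hyperplane $\by\cdot\be=t$ equals $-2\Phi'(2t)$, which gives \eqref{radon}.

Let $\bxi\in\bk_0+\Gd$ and $\by\in\supp f$. If $|A(\bxi)|$ exceeds a large constant, then
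\begin{equation}\label{far}
|A(\bxi+\by/\rho)-A(\bxi)|\le|A(\bxi)|/2 .
\end{equation}
Such points contribute nothing to $\Delta_\de$, and their contribution to $N_0(\la,\cdot)$ does not depend on $\by$. The remaining $O(\rho^{d-2})$ points satisfy
\[
A(\bxi+\by/\rho)=A(\bxi)+2\by\cdot\bxi/|\bxi|+O(\rho^{-2}).
\]
Each of them contributes $O(\de)$ to $\langle\Delta_\de\rangle$, which proves the bound for that quantity. By \eqref{radon},
\begin{align*}
\int\bigl(N_0(\la,\bk_0+\by/\rho)-n\bigr)f(\by)d\by&=\sum_{\bxi}\Phi(A(\bxi))+O(\rho^{d-4})\\
&=\sin2\pi(\alpha-q\la)\sum_{\bxi}\chi(A(\bxi))+O(\rho^{d-4}).
\end{align*}
With \eqref{sine} this gives the lower bound.

Now fix $\de$. By \eqref{far}, $D(\bxi+\by/\rho)\gg1+|A(\bxi)|$. The values of $A$ on $\bk_0+\Gd$ lie in a progression with step $1/q$, so the bound for $S_1$ follows. If $|\bm|>4K\rho$, then $S_2\ll\rho^{-2}S_1$. For the other $\bm\ne0$ it is enough to show that the system
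\[
A(\bxi)=t,\qquad A(\bxi+\bm)=t'
\]
has $O(\rho^{d-7/3})$ solutions $\bxi\in\bk_0+\Gd$ when $|t|,|t'|\ll\la$. The solutions lie on a sphere of radius $O(\rho)$ and on a hyperplane orthogonal to $\bm$. Order a basis of $\Gd$ so that its first vector is not orthogonal to $\bm$. Fix the last $d-3$ coordinates of $\bxi$, which can be done in $O(\rho^{d-3})$ ways. The remaining solutions lie on a circle of radius $r\ll\rho$. Any three of them span a lattice triangle, so its area is $\gg1$. This area is the product of the sides divided by $4r$, so an arc containing three solutions has length $\gg r^{1/3}$. Thus the circle contains $O(\rho^{2/3})$ solutions (this is Jarn\'ik's argument), and the lemma is proved.
\end{proof}

\section{Proof of the conjecture for singular potentials}

\begin{proof}[Proof of theorem \ref{main2}]
Subtracting a constant changes only $a'$ in \eqref{K}, so we may assume that $V$ has mean zero. In case (d) we dilate the lattice so that lemma \ref{rational} applies. Let $\langle\,\cdot\,\rangle$ be the average from lemma \ref{lowdim} in cases (a)--(c), and from lemma \ref{rational} in case (d). Put $\Theta=\rho^{(d-1)/2}$ in cases (a)--(c), and $\Theta=\rho^{d-2}$ in case (d). Let
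\[
\de=Z\Theta\rho^{2-d},
\]
where $Z\in(0,1)$ will be chosen later.

We first split $V$ as in lemma \ref{compare} so that, for each fixed $Z$,
\begin{equation}\label{small}
\langle\CE\rangle=o(\Theta),\qquad\rho\to\infty .
\end{equation}
In case (a), take $V'=0$. Then $\langle\CE\rangle\ll\log\rho$. In the other cases, let $V'$ be the function $V\mathbf 1_{\{|V|\le M\}}$ minus its mean. For large $M$ we have $|V''|\le|V|+1$, and
\[
\|V''\|_1\le2\|V\mathbf 1_{\{|V|>M\}}\|_1,\qquad\sum|\hat V'(\bm)|^2\le\|V\mathbf 1_{\{|V|\le M\}}\|_2^2 .
\]
In cases (b) and (d), take $M=\rho^{1/4}$. Then $\|V''\|_1=o(1/\log\rho)$ and $\|V'\|_2^2\ll\rho^{1/4}$. Lemmas \ref{lowdim} and \ref{rational} give
\[
\langle\CE\rangle\le o(\rho^{d-2})+O(\rho^{d-7/3+1/4}\log^2\rho)=o(\rho^{d-2}),
\]
and $\rho^{d-2}=\Theta$ in both cases. In case (c) we may assume $p\le2$, and we take $M=\rho$. Then $\|V''\|_1\ll\rho^{1-p}$ and $\|V'\|_2^2\ll\rho^{2-p}$, so
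\[
\langle\CE\rangle\ll\rho^{3-p}\log^2\rho=o(\rho^{3/2}).
\]
This proves \eqref{small}.

Suppose that no band contains $[\la-\de,\la+\de]$. Then $N(\la-\de,\bk)\le N(\la+\de,\bk')$ for all $\bk$ and $\bk'$. Indeed, otherwise the index $j=N(\la-\de,\bk)$ would satisfy $\la_j(\bk)<\la-\de$ and $\la_j(\bk')\ge\la+\de$. So there is an integer $n$ such that
\[
N(\la-\de,\bk)\le n\le N(\la+\de,\bk)\qquad\text{for all }\bk .
\]
By lemma \ref{compare},
\[
|N_0(\la,\bk)-n|\le\Delta_\de(\bk)+C\CE(\bk).
\]
Averaging, and using section 7 and \eqref{small}, we obtain
\[
\Theta\le C_3Z\Theta+o(\Theta),
\]
where $C_3$ does not depend on $Z$. If $Z<C_3^{-1}$, this is impossible for large $\la$. Hence $\zeta(\la)\ge Z\Theta\rho^{2-d}$ for all large $\la$, and the theorem follows.
\end{proof}

\end{document}
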